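\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\newtheorem*{dihedraltheorem}{Theorem \ref{thm:dihedral}}
\newtheorem*{mcgcor}{Corollary \ref{cor:mcg}}
\newtheorem*{linescor}{Corollary \ref{cor:lines}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Tw}{\mathcal{P}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
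\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\LM}{LM}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\id}{id}

\title{Exotic doubles of Gluck twists: A one-parameter approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Gluck twisting the standard 4-sphere along a loop of 2-knots can produce an exotic $S^4$-bundle over the circle, and that the double of this bundle can be exotic as well. The loop is a rigid rotation of the roll-spun figure-eight knot. More precisely, Gluck twisting embeds a dihedral group of symmetries of this knot as a retract of the smooth mapping class group of $S^4$, which is therefore non-abelian. As an application, the space of smoothly embedded 2-spheres isotopic to a line in $\CP^2$ is not simply connected.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Gluck twist} $\Sigma_S$ of a 2-knot $S\subset S^4$ is the homotopy 4-sphere obtained by cutting out a neighbourhood of $S$ and regluing it with a rotation \cite{Glu62}. The Gluck conjecture asserts that $\Sigma_S$ is always diffeomorphic to $S^4$. Gabai, Naylor, and Schwartz \cite{GNS23} studied the weaker assertion that the \emph{double}
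\[\Sigma_{S\cs -S}=\partial(\Sigma_S^\circ\times I)\]
is always standard, or equivalently that $\Sigma_S^\circ\times I$ is always a 5-ball. Both assertions are hard to test, because a Gluck twist disappears after a connected sum with $\CP^2$ in either orientation. For instance, the recently announced exotic 4-spheres discussed in \cite{AP26} survive such a sum, and so cannot be Gluck twists.

In this paper, we prove that both assertions become false when the knot is allowed to depend on one parameter. Given a loop $\ell$ of 2-knots $S_s\subset S^4$, the Gluck twists $\Sigma_{S_s}$ form a smooth bundle $\Sigma_\ell$ over the circle, and their doubles form a bundle $\Sigma_{\ell\cs-\ell}$. We call an $S^4$-bundle \emph{exotic} if it is topologically but not smoothly trivial.

\begin{maintheorem}
There are loops $\ell$ and $\ell'$ of 2-knots in $S^4$, each given by rigidly rotating the roll-spun figure-eight knot, with the following properties.
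\begin{enumerate}
\item The Gluck twist $\Sigma_\ell$ and its double $\Sigma_{\ell\cs-\ell}$ are both exotic $S^4$-bundles. In particular, the 5-balls $\Sigma_{S_s}^\circ\times I$ form a non-trivial bundle.
\item The Gluck twist $\Sigma_{\ell'}$ is an exotic $S^4$-bundle whose double is trivial.
\end{enumerate}
\end{maintheorem}

Every fibre of these bundles is standard, and we do not settle the Gluck conjecture or the questions of \cite{GNS23} for a single knot. The theorem does show that Gluck twisting creates smooth exotica in the standard 4-sphere itself. It also shows that neither Gluck twists nor their doubles can be standardized by a procedure depending continuously on the knot.

Theorem \ref{thm:main} follows from a statement about symmetries. A finite group acting on $(S^4,S)$, linearly near $S$, acts on $\Sigma_S$ up to isotopy (Lemma \ref{lem:hom}). We find that this can turn linear symmetries into non-trivial mapping classes.

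\begin{dihedraltheorem}
The roll-spun figure-eight knot is invariant under a dihedral group $\Gamma\subset O(5)$ of order eight, for which Gluck twisting induces a split injection $\Gamma\to\pi_0\Diff(S^4)$.
\end{dihedraltheorem}

\begin{mcgcor}
The group $\pi_0\Diff(S^4)$ is non-abelian, and $\pi_0\Diff^+(S^4)$ has a direct summand $\Z_2\oplus\Z_2$ whose factors are exchanged by reflection. Moreover, $S^4$ is the only sphere with an orientation-reversing diffeomorphism whose square is not isotopic to the identity.
\end{mcgcor}

Since they come from Gluck twists, the classes in this summand die in every 4-manifold whose universal cover is not spin (Theorem \ref{thm:nonspin}). Applied to $\CP^2$, this gives the following.

\begin{linescor}
The fundamental group of the space of smoothly embedded oriented 2-spheres in $\CP^2$ isotopic to a complex line surjects onto $\Z_2\oplus\Z_2$.
\end{linescor}

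The closest earlier work is the recent preprint of Kang, Park, and Taniguchi \cite{KPT26}, on which our proof depends. They detect a $\Z_2$ summand of $\pi_0\Diff^+(S^4)$ by expressing an invariant of Lin and Mukherjee \cite{LM21}, for branched covering involutions, in terms of Miyazawa's invariant of 2-knots \cite{Miy23}. Another exotic diffeomorphism has been announced by Gabai, Gay, and Hartman \cite{GGH25}; we do not use it. Branched covers of twist-roll spun knots were studied by Hughes, Kim, and Miller \cite{HKM24}, and Kuhrman showed that Miyazawa's homotopy sphere is a Gluck twist (see \cite[\S4]{JT26}). Our cut-and-paste description of rolling follows Plotnick \cite{Plo84}.

All of the gauge theory we need is quoted in Theorems \ref{thm:KPT} and \ref{thm:Miy}, and our own arguments are topological. We produce an exotic involution of $S^4$ by an equivariant Gluck twist. The amphichirality of the figure-eight knot then gives this involution an orientation-reversing square root up to isotopy, which forces the Lin--Mukherjee invariant to differ from its mirror image.

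\subsection*{Organization}
Section \ref{sec:loops} defines Gluck twists of loops and of symmetries. In Section \ref{sec:knot}, we construct the symmetric 2-knot and identify an involution of its Gluck twist as a branched covering transformation. Theorems \ref{thm:dihedral} and \ref{thm:main} are proved in Section \ref{sec:main}, and Section \ref{sec:applications} contains the applications and some questions.

\section{Gluck twists of loops and symmetries}\label{sec:loops}

\subsection{Mapping classes of the 4-sphere}

Manifolds and maps are smooth unless stated otherwise. Corners are rounded without comment, and when a compact group acts we use invariant collars for all gluings. Write $\Mod=\pi_0\Diff(S^4)$, and let $\Mod^+$ be the subgroup of orientation-preserving classes. Let $c$ be the reflection in the equator, and for $f\in\Mod^+$ put $\bar f=cfc$. Thus $\Mod=\Mod^+\rtimes\langle c\rangle$. The following facts are well known.

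\begin{lemma}\label{lem:standard}
\leavevmode
\begin{enumerate}
\item Extension by the identity, using any orientation-preserving embedding $B^4\subset S^4$, gives the same isomorphism $\pi_0\Diff_\partial(B^4)\to\Mod^+$.
\item The group $\Mod^+$ is abelian, and its elements are topologically isotopic to the identity.
\item Conjugation by any orientation-reversing class sends $f\in\Mod^+$ to $\bar f$.
\item If an element of $\Diff_\partial(B^4)$ represents $f$, then its double, a diffeomorphism of $B^4\cup-B^4=S^4$, represents $f\bar f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restriction to a ball is a fibration $\Diff^+(S^4)\to\Emb^+(B^4,S^4)$ with fibre $\Diff_\partial(B^4)$, and $SO(5)$ maps to the base by a homotopy equivalence. This gives the isomorphism in (1), which is independent of the embedding because the base is connected. Two classes can therefore be given disjoint supports in balls, and (2) follows from this and the Alexander trick. Statement (3) holds because $\Mod^+$ is abelian. For (4), take $B^4$ to be a hemisphere.
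\end{proof}

\subsection{Loops of 2-knots and their doubles}

Let $R_\alpha$ be the rotation of $S^2$ by $\alpha$ about the axis through the poles, and define
\[\tau\colon S^2\times S^1\to S^2\times S^1,\qquad \tau(x,e^{i\alpha})=(R_\alpha x,e^{i\alpha}).\]

\begin{definition}
A \bit{framed 2-knot} is an orientation-preserving embedding $e\colon S^2\times D^2\to S^4$. Write $S=e(S^2\times 0)$, and let $E$ be the closure of the complement of the image of $e$. The \bit{Gluck twist} $\Sigma_S$ is formed from $E$ and $S^2\times D^2$ by gluing $p\in S^2\times S^1$ to $e(\tau p)\in\partial E$. It is oriented compatibly with $E$.

A \bit{loop of 2-knots} is a smooth family $\ell=(e_s)_{s\in\R/\Z}$ of framed 2-knots. Performing the same construction for each $s$ gives a smooth bundle $\Sigma_\ell\to S^1$, the \bit{Gluck twist of $\ell$}.
\end{definition}

The \emph{monodromy} of a bundle over $\R/\Z$ is the isotopy class of the time-one map of a trivialization over $[0,1]$. The bundle is trivial exactly when its monodromy is. For a loop $\ell$, choose an ambient isotopy $H_s$ of $S^4$ with $H_0=\id$ and $H_se_0=e_s$. We may assume that $H_1$ is the identity near the image of $e_0$. Let $h=H_1|_E$. Then
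\begin{equation}\label{eq:h}
\begin{aligned}
&h\cup\id\colon S^4\to S^4\text{ is isotopic to the identity, and}\\
&h\cup\id\colon \Sigma_{S_0}\to\Sigma_{S_0}\text{ represents the monodromy of }\Sigma_\ell.
\end{aligned}
\end{equation}
If $\Sigma_{S_0}$ is standard, we regard the monodromy as an element of $\Mod^+$. By Lemma \ref{lem:standard}(2), it does not depend on the orientation-preserving identification $\Sigma_{S_0}\cong S^4$, and $\Sigma_\ell$ is exotic if and only if its monodromy is non-trivial.

To double a loop, let $D_\pm\subset S^2$ be the northern and southern hemispheres, and consider the 4-balls $B^4_s=S^4-\interior e_s(D_+\times D^2)$. The double of $B^4_s$ is a 4-sphere. It contains the double of $e_s(D_-\times D^2)$, which is a framed neighbourhood of $S_s\cs-S_s$. These 4-spheres form a bundle whose monodromy is the double of $H_1|_{B^4_0}$. This bundle is trivial by \eqref{eq:h} and Lemma \ref{lem:standard}(4).

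\begin{definition}
The \bit{double} $\ell\cs-\ell$ is the loop of 2-knots $S_s\cs-S_s\subset S^4$ given by a trivialization of this bundle. The choice of trivialization does not affect $\Sigma_{\ell\cs-\ell}$.
\end{definition}

\begin{lemma}\label{lem:double}
Put $\Sigma_{S_s}^\circ=\Sigma_{S_s}-\interior(D_+\times D^2)$. Then $\Sigma_{\ell\cs-\ell}$ is the fibrewise boundary of the bundle with fibres $\Sigma_{S_s}^\circ\times I$. If $\Sigma_{S_0}$ is standard and $\Sigma_\ell$ has monodromy $f$, then $\Sigma_{\ell\cs-\ell}$ is an $S^4$-bundle with monodromy $f\bar f$.
\end{lemma}

\begin{proof}
The rotations $R_\alpha$ preserve $D_\pm$ and commute with the reflection exchanging them. Hence twisting the double of $B^4_s$ gives the double of $\Sigma_{S_s}^\circ$, and the monodromy is the double of $(h\cup\id)|_{\Sigma_{S_0}^\circ}$. If $\Sigma_{S_0}$ is standard, then $\Sigma_{S_0}^\circ$ is a 4-ball and Lemma \ref{lem:standard}(4) applies.
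\end{proof}

\subsection{Gluck twisting a symmetry}

\begin{definition}
Let $\Gamma\subset O(5)$ be a finite group. A framed 2-knot $e$ is \bit{$\Gamma$-symmetric} if there is a homomorphism $g\mapsto(a_g,b_g)$ from $\Gamma$ to $O(3)\times O(2)$ such that $g\circ e=e\circ(a_g\times b_g)$.

A \bit{twisted extension} of $g\in\Gamma$ is a diffeomorphism of $\Sigma_S$ which equals $g$ on $E$, and which on $S^2\times D^2$ has the form $(x,z)\mapsto(A(z)x,b_gz)$ for some map $A\colon D^2\to O(3)$.
\end{definition}

\begin{lemma}\label{lem:hom}
Every $g\in\Gamma$ has a twisted extension, whose isotopy class $\G(g)$ depends only on $g$. The map $\G\colon\Gamma\to\pi_0\Diff(\Sigma_S)$ is a homomorphism.
\end{lemma}

\begin{proof}
On $S^2\times S^1$, a twisted extension must equal $\tau^{-1}(a_g\times b_g)\tau$. That is,
\[A(z)=R_{\arg(b_gz)}^{-1}\,a_g\,R_{\arg z}\qquad\text{for }|z|=1.\]
Up to a constant factor, this is a product of two essential loops in $SO(3)$. It is therefore null-homotopic, and extends over $D^2$. Since $\pi_2(SO(3))=0$, the extension is unique up to homotopy rel boundary. Finally, the composition of twisted extensions of $g$ and $g'$ is a twisted extension of $gg'$.
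\end{proof}

Note that $g$ may reverse the orientation of $S^4$, in which case $\G(g)$ reverses that of $\Sigma_S$.

\begin{lemma}\label{lem:rotation}
Suppose that $g\in\Gamma$ lies in $SO(5)$ and that $(a_g,b_g)\in SO(3)\times SO(2)$. Then there is a loop of 2-knots $S_s=g_s(S)$, with $g_s\in SO(5)$, whose Gluck twist has monodromy $\G(g)$.
\end{lemma}

\begin{proof}
Choose paths of rotations $g_s$, $a_s$, $b_s$ from the identity to $g$, $a_g$, $b_g$, constant near their ends. Then $e_s=g_s\circ e\circ(a_s\times b_s)^{-1}$ is a loop. By homotopy extension, the maps $\tau^{-1}(a_s\times b_s)\tau$ extend over $S^2\times D^2$ as a family $(x,z)\mapsto(A_s(z)x,b_sz)$, with $A_s\colon D^2\to SO(3)$ and $A_0\equiv\id$. Together with $g_s|_E$, these give diffeomorphisms $\Sigma_S\to\Sigma_{S_s}$ trivializing the bundle over $[0,1]$. The time-one map is a twisted extension of $g$.
\end{proof}

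\section{The roll-spun figure-eight knot}\label{sec:knot}

\subsection{A dihedral model}

View $S^3\subset\C^2$. For $|\zeta|=1$ and $y\in\C$, write $[\zeta,y]=(\zeta,y)/\sqrt{1+|y|^2}$. Let $q(\theta)=\cos2\theta+i\sin4\theta$. The curve
\[K=\{[e^{3i\theta},q(\theta)]\}\]
is the usual parametrization of the figure-eight knot as the closure of the 3-braid $(\sigma_1^{-1}\sigma_2)^2$, with axis $\{z_1=0\}$. For small $\varepsilon>0$, the map
\[n(\theta,w)=[e^{3i\theta},q(\theta)+\varepsilon w],\qquad |w|\le1,\]
parametrizes a tubular neighbourhood of $K$. Let $C$ be its closed complement. The framing given by $n$ is the blackboard framing, which is the Seifert framing since the braid has writhe zero. The rotation $\rho(z_1,z_2)=(-z_1,z_2)$ about the axis satisfies $\rho(n(\theta,w))=n(\theta+\pi,w)$.

Let $Q=S^3\times\R/2\pi\Z$, and define orientation-reversing diffeomorphisms of $Q$ by
\[r(z_1,z_2,t)=(-iz_1,-\bar z_2,t+\tfrac\pi2),\qquad \kappa(z_1,z_2,t)=(\bar z_1,\bar z_2,-t).\]
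They satisfy $r^4=\kappa^2=1$ and $\kappa r\kappa=r^{-1}$, and generate a dihedral group $\Gamma$ of order eight. Its centre is generated by
\[r^2(x,t)=(\rho x,t+\pi),\]
and its orientation-preserving subgroup is $\Gamma^+=\{1,r^2,r\kappa,r^3\kappa\}$.

Let $V=\R/2\pi\Z\times D^2$, with coordinates $(u,w)$. We identify $S^1\times V$ with a neighbourhood of the torus $K\times S^1\subset Q$ by
\begin{equation}\label{eq:coords}
(t,u,w)\longmapsto(n(t+u,w),t).
\end{equation}
Since $q(\theta+\frac\pi2)=-\overline{q(\theta)}$ and $q(-\theta)=\overline{q(\theta)}$, in these coordinates
\begin{equation}\label{eq:action}
r(t,u,w)=(t+\tfrac\pi2,u,-\bar w),\qquad \kappa(t,u,w)=(-t,-u,\bar w).
\end{equation}
Let $B\subset V$ be the 3-ball $\{u^2+|w|^2\le\frac14\}$, and let $X$ be the result of replacing $S^1\times B\subset Q$ with $D^2\times\partial B$. Thus
\[X=(C\times S^1)\cup\Tw,\qquad\text{where}\qquad \Tw=\big(S^1\times(V-\interior B)\big)\cup(D^2\times\partial B).\]
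By \eqref{eq:action}, the action of $\Gamma$ extends linearly over $D^2\times\partial B$. The coordinate $w$ is defined on all of $\Tw$, and the circle action translating $t$ extends over $\Tw$ by rotating $D^2$.

\begin{definition}
For the rest of this section and the next, $S$ is the 2-sphere $\{w=0\}\subset\Tw$. It consists of an annulus in $K\times S^1$ and the two disks $D^2\times\{(\pm\frac12,0)\}$.
\end{definition}

The part of $V-\interior B$ with $|w|\le\frac14$ is a union of $u$-intervals, one for each $w$. Rescaling each of them affinely to $[-1,1]$ identifies $\{|w|\le\frac14\}\subset\Tw$ with $S^2\times D^2$, where $S^2=\partial(D^2\times[-1,1])$. We use this to frame $S$. The circle action on $\Tw$ restricts to $R_\alpha\times\id$, and so we denote it by $R_\alpha$ as well. By \eqref{eq:action}, the group $\Gamma$ acts on $S^2\times D^2$ through $O(3)\times O(2)$. Explicitly, $a_r=R_{\pi/2}$, the map $a_\kappa$ is a half turn exchanging the poles, and $b_r$ and $b_\kappa$ are reflections. In particular, $\Gamma^+$ acts through $SO(3)\times SO(2)$, and $r^2$ acts as $R_\pi\times\id$.

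\begin{lemma}\label{lem:linear}
The manifold $X$ is equivariantly diffeomorphic to $S^4$ with an orthogonal action of $\Gamma$. Hence $S$ is a $\Gamma$-symmetric 2-knot.
\end{lemma}

\begin{proof}
For $v\in[0,1]$, the formula
\[(t,u,w)\longmapsto\big([e^{3i(t+u)},\,v\,q(t+u)+\varepsilon w],\,t\big)\]
defines an equivariant embedding $S^1\times B\to Q$, since $|u|<\pi/3$ on $B$. By equivariant isotopy extension, we may construct $X$ using the embedding with $v=0$ in place of $v=1$. Now change coordinates on $Q$ by $(z_1,z_2,t)\mapsto(e^{-3it}z_1,z_2,t)$. The action becomes
\[r(z_1,z_2,t)=(z_1,-\bar z_2,t+\tfrac\pi2),\qquad\kappa(z_1,z_2,t)=(\bar z_1,\bar z_2,-t),\]
and the embedding becomes the product of $\id_{S^1}$ with $(u,w)\mapsto[e^{3iu},\varepsilon w]$. The latter is an equivariant tubular neighbourhood of the fixed point $(1,0)\in S^3$, and so is equivariantly isotopic to the standard parametrization of the hemisphere centred there. Therefore $X\cong(B^3\times S^1)\cup(S^2\times D^2)=\partial(B^3\times D^2)$, with $\Gamma$ acting orthogonally on each factor.
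\end{proof}

\begin{lemma}\label{lem:rollspin}
The 2-knot $S$ is the roll spin of $K$, and $\Sigma_S$ is diffeomorphic to $S^4$.
\end{lemma}

\begin{proof}
After removing $S^1\times\interior B$, the pair $(Q,K\times S^1)$ fibres over the $t$-circle. The fibre is the knotted arc $(B^3,K^\circ)$, with boundary trivialized by $(u,w)$. The pair $(X,S)$ is thus the deform spin of $K$ by the monodromy, in the sense of Litherland \cite{Lit79}. Choose a function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. The maps $n(\theta,w)\mapsto n(\theta+t\chi(|w|),w)$, extended by the identity over $C$, trivialize the bundle over $[0,2\pi]$. At $t=2\pi$ we obtain a Dehn twist of the peripheral torus along the Seifert longitude, which is one roll.

Naylor and Schwartz \cite{NS22} proved that every twist-roll spin of a knot with unknotting number one has standard Gluck twist. (Dukes \cite{Duk26} has repaired the proof of a result that they use.) This applies to the figure-eight knot.
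\end{proof}

\subsection{The central involution}

Since $R_\pi\times\id$ commutes with $\tau$, the element $r^2$ has a twisted extension with $A\equiv R_\pi$. This is an honest involution
\[\iota\colon\Sigma_S\to\Sigma_S\]
representing $\G(r^2)$. We will describe it in terms of the 3-manifold $Y$ obtained by Dehn filling $C$ along the curve $m(\alpha)=n(\alpha,e^{i\alpha})$, which has slope $\pm1$. On $\partial C$, the rotation $\rho$ is translation by half of the Seifert longitude. This longitude meets $m$ once, so $\rho$ extends to the filling solid torus as a free translation by half of its core. We continue to write $\rho$ for the resulting involution of $Y$.

\begin{lemma}\label{lem:pretzel}
The map $\rho\colon Y\to Y$ is the deck transformation of the double cover of $S^3$ branched along the pretzel knot $P(-2,3,7)$ or its mirror.
\end{lemma}

\begin{proof}
In $S^3/\rho=S^3$, the knot $K$ descends to the closure $K'$ of $\beta=\sigma_1^{-1}\sigma_2$, which is unknotted. The framing descends to the blackboard framing of $K'$, which is again the Seifert framing. So $m$ descends to a curve of slope $\pm\frac12$, and $Y/\rho=S^3_{\pm1/2}(K')=S^3$. The branch set $J$ is the image of the braid axis after this surgery.

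The union of $K'$ and its axis is the two-bridge link $6^2_2$ (see, e.g., \cite{Hir10}). The components of a two-bridge link can be exchanged by an isotopy, so the axis is itself a closure of $\beta$ with braid axis $K'$. The surgery inserts two full twists into this braid. Let $\Delta=\sigma_1\sigma_2\sigma_1$. Since $\beta$ is conjugate to its mirror, $J$ is the closure of $\Delta^4\beta$, up to mirroring. The full twist $\Delta^2=\sigma_2^2\sigma_1\sigma_2^2\sigma_1$ is central, so, writing $\sim$ for conjugacy,
\[\Delta^4\beta=\Delta^2\sigma_2^2\sigma_1\sigma_2^3\sim\Delta^2\sigma_1\sigma_2^5=\sigma_1\Delta\sigma_1^5\Delta\sim\sigma_1^3\sigma_2\sigma_1^7\sigma_2.\]
The closure of $\sigma_1^j\sigma_2\sigma_1^k\sigma_2$ is the pretzel link $P(-2,j,k)$.
\end{proof}

For a 2-knot $F\subset S^4$, let $M(F)$ be the result of surgery on $F$, i.e.\ the union of its exterior with $S^1\times B^3$.

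\begin{lemma}\label{lem:key}
The involution $\iota$ is the deck transformation of a double cover $\Sigma_S\to S^4$ branched along a 2-knot $F$, and $M(F)$ is diffeomorphic to the mapping torus of $\rho\colon Y\to Y$.
\end{lemma}

\begin{proof}
We move the regluing away from $S$, and then compute the quotient.

\medskip
\textbf{Step 1.} Let $\Tw_0=\{|w|\ge\frac14\}\subset\Tw$. The function $\arg w$ is defined on $\Tw_0$ and invariant under the circle action. Hence
\[\Phi(p)=R_{\arg w(p)}(p)\]
is a diffeomorphism of $\Tw_0$. It commutes with $R_\pi$, and restricts to $\tau$ on $\{|w|=\frac14\}$. Extending it by the identity on $S^2\times D^2$ gives an $R_\pi$-equivariant diffeomorphism from $\Tw$ to the Gluck twist of $\Tw$ along $S$. We may therefore write
\begin{equation}\label{eq:reglue}
\Sigma_S=(C\times S^1)\cup_\Phi\Tw,\qquad \iota=r^2\cup R_\pi,
\end{equation}
where $(t,u,e^{i\alpha})\in\partial\Tw$ is glued to the point of $\partial C\times S^1$ with coordinates $(t+\alpha,u,e^{i\alpha})$. The fixed set of $\iota$ is the 2-sphere $0\times\partial B\subset D^2\times\partial B$. Let $F$ be its image in the manifold $\Sigma_S/\iota$.

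\medskip
\textbf{Step 2.} By Lemma \ref{lem:linear} and its proof, $r^2$ acts on $X=S^4$ as a half turn about a round 2-sphere. So $X/r^2\cong S^4$, and the image of $S$ in this quotient is a 2-sphere with neighbourhood $(S^2/R_\pi)\times D^2$. The rotation $R_\alpha$ descends to rotation of $S^2/R_\pi$ by $2\alpha$. Thus $\Sigma_S/\iota$ is obtained from $X/r^2$ by regluing this neighbourhood by $\tau^2$. Since $\tau^2$ extends over $S^2\times D^2$, we have $\Sigma_S/\iota\cong S^4$.

\medskip
\textbf{Step 3.} In the quotient of \eqref{eq:reglue}, surgery on $F$ replaces $(D^2/{\pm1})\times\partial B$ with $(\R/\pi\Z)\times B$. This turns $\Tw/R_\pi$ into $(\R/\pi\Z)\times V\cong T^2\times D^2$. Hence $M(F)$ is a filling of
\[Z=(C\times S^1)/r^2\]
by $T^2\times D^2$. Such a filling is determined up to diffeomorphism by the curve in $\partial Z\cong T^3$ to which the meridian $\mathrm{pt}\times\partial D^2$ is glued. Here the meridian is $\alpha\mapsto(0,0,e^{i\alpha})$, which is glued to $\alpha\mapsto(\alpha,0,e^{i\alpha})$. By \eqref{eq:coords}, the filling curve is the image in $Z$ of
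\[\alpha\longmapsto(m(\alpha),\alpha)\in\partial C\times S^1.\]

\medskip
\textbf{Step 4.} There is a $\rho$-invariant map $\varphi\colon C\to\R/2\pi\Z$ with $\varphi(n(\theta,e^{i\alpha}))=\alpha$. Indeed, $n$ descends to the Seifert framing of $K'$, so the angle $\alpha$ extends over the exterior $C/\rho$ of $K'$, and we pull back such an extension. The diffeomorphism $(x,t)\mapsto(x,t-\varphi(x))$ of $C\times S^1$ commutes with $r^2$. It thus descends to $Z$, where it takes the filling curve to the image of $m\times0$. The filling of $Z$ along this last curve is
\[(Y\times S^1)\big/\big((y,t)\sim(\rho y,t+\pi)\big),\]
which is the mapping torus of $\rho$.
\end{proof}

\section{Main results}\label{sec:main}

We now state the results we need from Seiberg--Witten theory. Miyazawa \cite{Miy23} associates an odd positive integer $|\deg F|$ to each 2-knot $F\subset S^4$.

\begin{theorem}[{\cite[\S1 and Theorem 1.6]{KPT26}}]\label{thm:KPT}
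The $\mathrm{Pin}(2)$-equivariant families Bauer--Furuta invariant of \cite{LM21} defines, for each oriented homotopy 4-sphere $\Sigma$, a homomorphism $\LM\colon\pi_0\Diff^+(\Sigma)\to\Z_2$, natural under orientation-preserving diffeomorphisms, with the following properties.
\begin{enumerate}
\item If $\Sigma$ is the double cover of $S^4$ branched along a 2-knot $F$, then $\LM$ is non-zero on the deck transformation if and only if $|\deg F|\equiv\pm3\pmod 8$.
\item If a metric $g$ is joined to $f^*g$ by a path of metrics of positive scalar curvature, then $\LM(f)=0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{Miy23}, \cite[Proposition 7.3]{MPT25}}]\label{thm:Miy}
\leavevmode
\begin{enumerate}
\item The number $|\deg F|$ depends only on the oriented diffeomorphism type of $M(F)$.
\item The 2-twist spin $F_0$ of $P(-2,3,7)$ has $|\deg F_0|=3$.
\end{enumerate}
\end{theorem}

Part (1) is the surgery formula of Miyazawa, Park, and Taniguchi, which identifies $|\deg F|$ with the absolute degree of the real Bauer--Furuta map of the connected double cover of $M(F)$; see also \cite[\S1]{KPT26}. For part (2), Miyazawa shows that if a knot $J$ has determinant one and $k+2l\equiv2\pmod4$, then the invariant of its $k$-twist $l$-roll spin equals his knot invariant $|\deg J|$. He computes $|\deg P(-2,3,7)|=3$, and we take $(k,l)=(2,0)$.

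Using Lemma \ref{lem:rollspin}, fix an orientation-preserving diffeomorphism $\Sigma_S\cong S^4$. Lemmas \ref{lem:hom} and \ref{lem:linear} then give a homomorphism $\G\colon\Gamma\to\Mod$.

\begin{lemma}\label{lem:centre}
We have $\LM(\G(r^2))=1$.
\end{lemma}

\begin{proof}
By Zeeman's theorem \cite{Zee65}, $M(F_0)$ is the mapping torus of the deck transformation of the double branched cover of $P(-2,3,7)$. By Lemmas \ref{lem:pretzel} and \ref{lem:key}, it is diffeomorphic to $M(F)$, where $F$ is the branch set of $\iota$. The mapping torus of an involution has an orientation-reversing diffeomorphism, given by reflecting the base circle, so we may assume that the orientations agree. Theorem \ref{thm:Miy} gives $|\deg F|=3$, and the claim follows from Theorem \ref{thm:KPT}(1).
\end{proof}

\begin{theorem}\label{thm:dihedral}
The roll-spun figure-eight knot is invariant under a dihedral group $\Gamma\subset O(5)$ of order eight, for which Gluck twisting induces a split injection $\G\colon\Gamma\to\pi_0\Diff(S^4)$.
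\end{theorem}

\begin{proof}
Let $\mathcal D=(\Z_2\oplus\Z_2)\rtimes\Z_2$, where the last factor exchanges the first two. Since $\Mod=\Mod^+\rtimes\langle c\rangle$, the formula
\[\Lambda(fc^j)=\big((\LM(f),\LM(\bar f)),\,j\big)\]
defines a homomorphism $\Lambda\colon\Mod\to\mathcal D$. By Lemma \ref{lem:centre}, the kernel of $\Lambda\circ\G$ does not contain $r^2$. Every non-trivial normal subgroup of $\Gamma$ contains $r^2$, so $\Lambda\circ\G$ is injective. Both $\Gamma$ and $\mathcal D$ have order eight, so it is an isomorphism, and $(\Lambda\circ\G)^{-1}\circ\Lambda$ is a left inverse of $\G$.
\end{proof}

\begin{remark}\label{rem:values}
The proof shows that $f\mapsto(\LM(f),\LM(\bar f))$ maps $\G(\Gamma^+)$ isomorphically onto $\Z_2\oplus\Z_2$. The central element $r^2$ goes to $(1,1)$, while $r\kappa$ and $r^3\kappa$ go to $(1,0)$ and $(0,1)$ in some order. In particular, the Lin--Mukherjee invariant depends on the orientation of $S^4$.
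\end{remark}

\begin{theorem}\label{thm:main}
There are loops $\ell$ and $\ell'$ of 2-knots in $S^4$, each given by rigidly rotating the roll-spun figure-eight knot, with the following properties.
\begin{enumerate}
\item The Gluck twist $\Sigma_\ell$ and its double $\Sigma_{\ell\cs-\ell}$ are both exotic $S^4$-bundles. In particular, the 5-balls $\Sigma_{S_s}^\circ\times I$ form a non-trivial bundle.
\item The Gluck twist $\Sigma_{\ell'}$ is an exotic $S^4$-bundle whose double is trivial.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{lem:rotation} applies to every $g\in\Gamma^+$, and gives a loop whose Gluck twist has monodromy $\G(g)$. Since $\G(\kappa)$ reverses orientation, Lemma \ref{lem:standard}(3) gives $\overline{\G(g)}=\G(\kappa g\kappa)$. By Lemma \ref{lem:double}, the double therefore has monodromy $\G(g\kappa g\kappa)$.

Let $\ell$ be the loop for $g=r\kappa$. Then $g\kappa g\kappa=r^2$, so both monodromies are non-trivial by Theorem \ref{thm:dihedral}. The bundle of 5-balls is non-trivial because its boundary is. Let $\ell'$ be the loop for $g=r^2$. Then $\G(g)\neq1$, but $g\kappa g\kappa=1$. All of these bundles are topologically trivial by Lemma \ref{lem:standard}(2).
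\end{proof}

\begin{remark}
In \cite{GNS23}, Gluck balls with standard doubles are proposed as candidate counterexamples to the Schoenflies conjecture. The loop $\ell'$ realizes this proposal with one parameter. The equators of its doubles form a loop of 3-spheres in a fixed $S^4$, and the Gluck balls that they bound form a non-trivial bundle.
\end{remark}

\section{Applications and questions}\label{sec:applications}

We first record two consequences for the 4-sphere itself.

\begin{corollary}\label{cor:mcg}
The group $\pi_0\Diff(S^4)$ is non-abelian, and $\pi_0\Diff^+(S^4)$ has a direct summand $\Z_2\oplus\Z_2$ whose factors are exchanged by reflection. Moreover, $S^4$ is the only sphere with an orientation-reversing diffeomorphism whose square is not isotopic to the identity.
\end{corollary}

\begin{proof}
The first sentence follows from Theorem \ref{thm:dihedral} and Remark \ref{rem:values}. The class $\G(r)$ reverses orientation and has order four. For $n\le3$, the group $\pi_0\Diff^+(S^n)$ is trivial (see \cite{Hat83}). For $n\ge5$, gluing two balls identifies it with the group of homotopy $(n+1)$-spheres \cite{Cer70}. Conjugation by a reflection $c$ reverses the orientation of the glued manifold, and so acts by inversion. Thus $(fc)^2=f(cfc)=1$ for every orientation-preserving class $f$.
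\end{proof}

The space of positive scalar curvature metrics on $S^4$ is shown to be disconnected in \cite{KPT26}.

\begin{corollary}
The space of positive scalar curvature metrics on $S^4$ has at least four path components, and some component is not preserved by reflection.
\end{corollary}

\begin{proof}
Let $g_0$ be the round metric. If $f^*g_0$ lies in the component of $g_0$, then so does $c^*f^*g_0=\bar f^*g_0$, and Theorem \ref{thm:KPT}(2) gives $\LM(f)=\LM(\bar f)=0$. By Remark \ref{rem:values}, the four classes in $\G(\Gamma^+)$ take $g_0$ to four different components, two of which are exchanged by $c$.
\end{proof}

The next result is a one-parameter form of the fact that Gluck twists are absorbed by a spherical class of odd square \cite{AY13}. It applies to every element of $\G(\Gamma^+)$.

\begin{theorem}\label{thm:nonspin}
Let $f\in\Mod^+$ be the monodromy of the Gluck twist of a loop of 2-knots with standard Gluck twists. Let $W$ be a connected oriented 4-manifold whose universal cover is not spin. Then a diffeomorphism of $W$ which is supported in a ball, and represents $f$ there, is isotopic to the identity.
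\end{theorem}

\begin{proof}
Let $E$ and $h$ be as in \eqref{eq:h}, and let $\gamma$ be a circle in a ball in $W$. A framing of $\gamma$ allows us to replace a neighbourhood $B^3\times S^1$ of $\gamma$ with $E$. The exterior of $\gamma$ is $W\cs(S^2\times D^2)$, and its two framings differ by $\tau$, so they give $W\cs S^4$ and $W\cs\Sigma_{S_0}$. In the first manifold, $h\cup\id$ is isotopic to the identity, by \eqref{eq:h} and Lemma \ref{lem:standard}(1). In the second, it is supported in a ball and represents $f$. It thus suffices to find an isotopy of $\gamma$ taking one framing to the other, since extending it to $W$ conjugates these two diffeomorphisms.

For this we use a standard argument (cf.\ \cite[\S5.2]{GS99}). By hypothesis, $w_2(W)$ is non-zero on some map $S^2\to W$. Sweeping $\gamma$ across this sphere gives a loop of circles, which we may assume to be embedded by general position. Their normal bundles form a rank three bundle over a torus, stably isomorphic to the pullback of $TW$. This bundle has $w_2\ne0$, so a framing transported around the loop returns as the other framing.
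\end{proof}

The space of complex lines in $\CP^2$ is simply connected. In contrast, let $\mathcal L$ be the space of all smoothly embedded oriented 2-spheres in $\CP^2$ isotopic to a complex line $L$.

\begin{corollary}\label{cor:lines}
The group $\pi_1(\mathcal L,L)$ surjects onto $\Z_2\oplus\Z_2$.
\end{corollary}

\begin{proof}
The exterior of each sphere in $\mathcal L$ is a 4-ball. A loop in $\mathcal L$ therefore gives a bundle of 4-balls, and its monodromy defines a homomorphism $\pi_1(\mathcal L,L)\to\pi_0\Diff^+(B^4)$. Since $\Diff^+(S^3)\simeq SO(4)$ \cite{Hat83}, the target is isomorphic to $\pi_0\Diff_\partial(B^4)\cong\Mod^+$. Given $f\in\G(\Gamma^+)$, implant it in a ball disjoint from $L$. By Theorem \ref{thm:nonspin}, it is the time-one map of an isotopy of $\CP^2$, and this isotopy drags $L$ around a loop with monodromy $f$. Now apply Remark \ref{rem:values}.
\end{proof}

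Our computation depends on the knotting of $S$, and it is natural to wonder whether the phenomenon does too.

\begin{question}
Is there a loop of unknotted 2-spheres, or of ribbon 2-knots, whose Gluck twist is exotic?
\end{question}

Finally, Theorem \ref{thm:nonspin} gives a necessary condition for a mapping class to come from a Gluck twist. We do not know whether it is sufficient.

\begin{question}
Suppose that $f\in\pi_0\Diff_\partial(B^4)$ dies in both $\CP^2$ and $\overline{\CP^2}$. Is $f$ the monodromy of the Gluck twist of a loop of 2-knots?
\end{question}

\end{document}
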